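# Sharp separation of points by adjoint linear systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an ample line bundle on a smooth complex projective $n$-fold $X$. We prove that $K_X+(n+r)L$ separates any $r$ distinct points. In particular $|K_X+(n+2)L|$ defines an injective morphism, which is the point-separation half of Fujita's very ampleness conjecture. We deduce this from a sharp numerical criterion for quasi-log canonical pairs. Its case $r=1$ proves the numerical form of Fujita's freeness conjecture, and the conjectures of Fujino and Fujino–Liu for semi-log canonical and quasi-log canonical pairs, in all dimensions. We also prove Kawamata's relative freeness conjecture.

## 1. Introduction

We work over $\mathbb C$. Points are closed, and subvarieties are closed and irreducible. A line bundle $M$ *separates* distinct points $x_1,\dots,x_r$ if $H^0(M)\to\bigoplus_i M|_{x_i}$ is surjective.

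Fujita conjectured that, for $L$ ample on a smooth projective $n$-fold, $K_X+(n+1)L$ is free and $K_X+(n+2)L$ is very ample. The stronger *numerical form* of the first statement predicts that $K_X+N$ is free if $N^n>n^n$ and $N^d\cdot Z\ge n^d$ for every subvariety $Z$ of dimension $d>0$.

The injectivity theorem of [F1] yields vanishing theorems that lift sections from the strata of semi-log canonical (slc) and quasi-log canonical (qlc) pairs. Fujino [F4, Conjecture 1.1] and Fujino–Liu [FL, Conjecture 1.2] conjectured that the numerical form holds for these pairs too.

### Previous results

- **Freeness.** OpenAI [O] recently proved that $K_X+(n+1)L$ is free for $X$ smooth and $L$ an ample line bundle. That theorem does not cover the numerical form, singular pairs, or separation of points.
- **The numerical form.** This was known for $n\le3$: see [R, Ka1, He] for smooth varieties and [F4, FL, L2] for slc and qlc pairs. In all dimensions, the Angehrn–Siu criterion with constant $n(n+1)/2$ in place of $n$ extends to qlc pairs [AS, Ko, L1].
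- **Separation of points.** Angehrn–Siu [AS] gave a bound quadratic in $n$. Han [Ha] obtained linear bounds with leading constant $C_0=1.776\ldots$. For example, he showed that $|mK_X|$ is birational for $m\ge 1+\lceil C_0n+3\sqrt{2en}\rceil$ when $K_X$ is Cartier, nef and big. The bound $n+2$ was known for $n\le2$ [R].

### New results

For a subvariety $Z\subset X$, let $n_Z$ be the least dimension of an irreducible component of $X$ containing $Z$. Thus $n_Z=\dim X$ if $X$ is equidimensional.

**Theorem A.** *Let $[X,\omega]$ be a projective qlc pair, for example a projective slc pair $(X,\Delta)$ with $\omega=K_X+\Delta$. Let $M$ be a Cartier divisor such that $N=M-\omega$ is ample, and let $x_1,\dots,x_r$ be distinct points. Suppose that every subvariety $Z$ of dimension $d>0$ containing some $x_i$ satisfies*
$$N^d\cdot Z\ \ge\ (n_Z+r-1)^d,$$
*with strict inequality if $Z$ is a component of $X$. Then $M$ separates $x_1,\dots,x_r$.*

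This is sharp for all $n$ and $r$. On $\mathbb P^n$, the choice $N=\mathcal O(n+r-1)$ gives $M=\mathcal O(r-2)$, which does not separate $r$ collinear points.

**Corollary 1.** *Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$. Then $K_X+mL$ separates any $r$ points if $m\ge n+r$, or if $m=n+r-1$ and $L^n\ge2$. In particular, $|K_X+(n+2)L|$ defines an injective morphism.*

**Corollary 2.** *Let $X$ be projective of dimension $n$.*

1. *If $X$ is slc and $K_X$ is ample and Cartier, then $|(n+2)K_X|$ is free and $|(n+3)K_X|$ defines an injective morphism. If $X$ has canonical singularities and $K_X$ is Cartier, nef and big, then $|(n+3)K_X|$ is birational.*
2. *If $(X,\Delta)$ is slc, $P$ is a nef Cartier divisor, and $aP-(K_X+\Delta)$ is ample for some $a>0$, then $|mP|$ is free for every integer $m\ge a+n$.*
3. *(Kawamata's conjecture [Ka2].) Let $f:Y\to X$ be a surjective morphism of smooth projective varieties, smooth over the complement of a simple normal crossing divisor. Let $L$ be an ample line bundle on $X$. Then $R^qf_*\omega_Y\otimes L^m$ is globally generated if $m\ge n+1$, or if $m=n$ and $L^n\geq2$.*

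Section 7 shows that no such bound exists in (3) without the normal crossing hypothesis.

Separation of tangent vectors, the other half of the very ampleness conjecture, is **not** proved here.

The core of the paper is the following statement.

**Theorem B.** *Let $X$ be a normal projective variety of dimension $n\ge1$, and $\Delta\ge0$ a $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. Assume that $(X,\Delta)$ is klt at the distinct points $x_1,\dots,x_r$. Let $L$ be an ample $\mathbb Q$-Cartier $\mathbb Q$-divisor with $L^{\dim Z}\cdot Z\ge1$ for every positive-dimensional subvariety $Z$ containing some $x_i$. Let*
$$c>n+r-2+(L^n)^{-1/n}.$$

*(a) There is an effective $D\sim_{\mathbb Q}c'L$ with $c'<c$ such that every $\{x_j\}$ is the centre of a divisor with log discrepancy $\le0$ for $(X,\Delta+D)$, and this pair is lc at some $x_i$.*

*(b) If $M$ is Cartier and $M-(K_X+\Delta)-cL$ is nef, then the sections of $M$ vanishing on the non-klt locus of $(X,\Delta)$ separate $x_1,\dots,x_r$.*

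### Method and credit

We cut down log canonical centres, using the specialization argument of Angehrn–Siu [AS] and a version of Helmke's deficit [He]. The usual loss comes from centres that are singular at the given points. We avoid it by choosing only a *linear series* at each step, and choosing no divisor until the end. The deficit, minimized over all bases of all the series, is semicontinuous. It can therefore be estimated at smooth points of the centres, and the estimates add up without loss.

The invariant $S_V$ below is a multipoint form of the invariant of [FO, BJ]. Bases compatible with two filtrations are used as in [AZ]. Deriving convexity from the summation formula is an idea of Xu–Zhuang [XZ]. Optimizing over bases in Fujita's problem, with semicontinuity on flag varieties, comes from [O]. We do not use the theorem of [O], its exponential functional, or the Brunn–Minkowski inequality.

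## 2. Adding valuations

In Sections 2–5 we keep the hypotheses of Theorem B. Fix an affine open set $U$ containing all $x_i$ on which $(X,\Delta)$ is klt. Ideals are nonzero ideals on $U$ unless stated otherwise. A nonzero section of a line bundle is identified with the ideal it defines.

A *valuation* means $v=q\operatorname{ord}_E$, where $q\in\mathbb Q_{\ge0}$ and $E$ is a prime divisor over $X$. We write $A(v)$ for $q$ times the log discrepancy of $E$ with respect to $(X,\Delta)$. The trivial valuation ($q=0$) has centre $X$.

For $z\in U$, let $\operatorname{Val}(z)$ be the set of valuations whose closed centre **contains** $z$. For such $v$, the number $v(\mathfrak a)\geq 0$ depends only on the stalk $\mathfrak a_z$. It is positive exactly when $\mathfrak a$ vanishes on the centre. Also $A(v)>0$ unless $v$ is trivial.

The first lemma is a case of the summation formula for multiplier ideals [Mu, JM]. We include a proof along the lines of [Mu].

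**Lemma 2.1.** *If $(X,\Delta;(\sum_\alpha\mathfrak a_\alpha)^b)$ is klt at $z\in U$, then $(X,\Delta;\prod_\alpha\mathfrak a_\alpha^{\lambda_\alpha})$ is klt at $z$ for some real $\lambda_\alpha\ge0$ with $\sum\lambda_\alpha=b$.*

*Proof.* By induction, it suffices to treat two ideals in the presence of a fixed formal product $\mathfrak b$ of ideals with nonnegative real exponents. Take a log resolution $\mu:Y\to U$ on which $\mathfrak b$ has divisor $B$ and
$$(\mathfrak a_1+\mathfrak a_2)\mathcal O_Y=\mathcal O(-G),\qquad \mathfrak a_i\mathcal O_Y=\mathcal O(-G-G_i).$$
The effective divisors $G_1,G_2$ are disjoint. Put
$$\mathcal L(s,t)=\mathcal O_Y\big(\lceil K_Y-\mu^*(K_X+\Delta)-B-bG-sG_1-tG_2\rceil\big),\qquad J(s,t)=\mu_*\mathcal L(s,t).$$
Then $J(0,0)$ is the multiplier ideal of $\mathfrak b(\mathfrak a_1+\mathfrak a_2)^b$, and $J(\lambda,b-\lambda)$ is that of $\mathfrak b\mathfrak a_1^\lambda\mathfrak a_2^{b-\lambda}$. Suppose that $J(\lambda,b-\lambda)\subset\mathfrak m_z$ for all $\lambda\in[0,b]$.

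For $\lambda<\lambda'\le b$, disjointness gives an exact sequence
$$0\to\mathcal L(\lambda,b-\lambda)\to\mathcal L(0,b-\lambda)\oplus\mathcal L(\lambda,b-\lambda')\to\mathcal L(0,b-\lambda')\to0.$$
By local vanishing, $R^1\mu_*$ of the first term is zero. For $\lambda'$ slightly larger than $\lambda$ we have $\mathcal L(\lambda,t)=\mathcal L(\lambda',t)$ for all $t$. Hence
$$J(0,b-\lambda')=J(0,b-\lambda)+J(\lambda',b-\lambda').$$

The set of $\lambda\in[0,b]$ with $J(0,b-\lambda)\subset\mathfrak m_z$ is an interval containing $0$. It contains its supremum, because $\mathcal L(0,t)$ is unchanged when $t$ increases slightly. By the last formula the supremum is $b$. Thus $J(0,0)\subset\mathfrak m_z$, a contradiction. ∎

For a finite list $\mathfrak a=(\mathfrak a_\alpha)$ of ideals, let $C_z(\mathfrak a)$ be the set of nonnegative rational vectors $(t,(a_\alpha))$ for which some $v\in\operatorname{Val}(z)$ satisfies
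$$A(v)\le t,\qquad v(\mathfrak a_\alpha)\ge a_\alpha\ \text{ for all }\alpha.$$
If $a\neq0$, choose $p>0$ with $p/a_\alpha\in\mathbb Z$ whenever $a_\alpha>0$. Rescaling valuations shows that
$$(t,a)\in C_z(\mathfrak a)\iff \Big(X,\Delta;\big(\textstyle\sum_{a_\alpha>0}\mathfrak a_\alpha^{p/a_\alpha}\big)^{t/p}\Big)\text{ is not klt at }z.\tag{1}$$

**Lemma 2.2.** *Given $v,w\in\operatorname{Val}(z)$ and finitely many ideals $\mathfrak a_\alpha$, there is $u\in\operatorname{Val}(z)$ with*
$$A(u)\le A(v)+A(w),\qquad u(\mathfrak a_\alpha)\ge v(\mathfrak a_\alpha)+w(\mathfrak a_\alpha)\ \text{ for all }\alpha.$$

*Proof.* Put $t=A(v)+A(w)$ and $a_\alpha=v(\mathfrak a_\alpha)+w(\mathfrak a_\alpha)$. Discard the indices with $a_\alpha=0$. If none remain, take $u$ trivial.

Otherwise suppose $(t,a)\notin C_z(\mathfrak a)$. By (1) and Lemma 2.1, the pair $(X,\Delta;\prod\mathfrak a_\alpha^{e_\alpha})$ is klt at $z$ for some $e_\alpha\ge0$ with $\sum e_\alpha a_\alpha=t$. Therefore
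$$A(v)\ge\sum e_\alpha v(\mathfrak a_\alpha),\qquad A(w)\ge\sum e_\alpha w(\mathfrak a_\alpha).$$
At least one inequality is strict, since $v,w$ are not both trivial. Adding them gives $t>t$. ∎

**Lemma 2.3.** *The set $C_z(\mathfrak a)$ is a rational polyhedral cone. Suppose the ideals vary in an algebraic family $\mathfrak a_y$ over a variety $T$, with all members nonzero. Then only finitely many cones $C_z(\mathfrak a_y)$ occur. For each vector $\gamma$, the set $\{(z,y):\gamma\in C_z(\mathfrak a_y)\}$ is closed in $U\times T$.*

*Proof.* Take a log resolution of $\Delta$ and the ideals. Let $E$ run over the components of its normal crossing divisor whose images contain $z$. For $v\in\operatorname{Val}(z)$, the numbers $t_E=v(E)$ satisfy
$$v(\mathfrak a_\alpha)=\sum t_E\operatorname{ord}_E\mathfrak a_\alpha,\qquad A(v)\ge\sum t_EA(\operatorname{ord}_E).$$
By this and Lemma 2.2, a nonnegative vector $(t,a)$ lies in $C_z(\mathfrak a)$ exactly when there are rational $t_E\ge0$ with $\sum t_EA(\operatorname{ord}_E)\le t$ and $\sum t_E\operatorname{ord}_E\mathfrak a_\alpha\ge a_\alpha$ for all $\alpha$. This proves polyhedrality.

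By generic smoothness and Noetherian induction, $T$ has a finite stratification with a simultaneous log resolution over each stratum. Only finitely many vectors $(A(\operatorname{ord}_E),(\operatorname{ord}_E\mathfrak a_{\alpha,y}))$ then occur, and hence only finitely many cones.

By (1), the last assertion is the standard closedness of the fibrewise non-klt locus in a family. That locus is constructible by the same stratification, and stable under specialization by inversion of adjunction [Ko, §7]. ∎

## 3. Tuples of valuations

For $\mathbf z=(z_1,\dots,z_r)\in U^r$, put $\operatorname{Val}(\mathbf z)=\prod_i\operatorname{Val}(z_i)$. Write $\mathbf x=(x_1,\dots,x_r)$. For a tuple $\mathbf v=(v_i)$ and a section $s$, define
$$A(\mathbf v)=\max_iA(v_i),\qquad \mathbf v(s)=\min_iv_i(s).$$

A *series* is a nonzero subspace $V\subset H^0(X,mL)$, where $m>0$ and $mL$ is Cartier. Put $\|V\|=m\dim V$ and
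$$S_V(\mathbf v)=\frac1{\|V\|}\ \max_{(s_j)\text{ basis of }V}\ \sum_j\mathbf v(s_j).$$
The subspaces $\{s:\mathbf v(s)\ge\lambda\}$ filter $V$. The maximum is attained by every basis *compatible* with this filtration, meaning that each subspace is spanned by part of the basis. Any two filtrations of a finite-dimensional vector space have a common compatible basis.

A *functional* is a finite expression
$$\Lambda=A-\sum_kc_kS_{V_k},\qquad c_k\in\mathbb Q_{\ge0}.$$
It satisfies $\Lambda(q\mathbf v)=q\Lambda(\mathbf v)$ for rational $q\ge0$.

**Lemma 3.1.** *Given $\mathbf v,\mathbf w\in\operatorname{Val}(\mathbf z)$, finitely many series $V$, and finitely many ideals $\mathfrak a$, there is $\mathbf u\in\operatorname{Val}(\mathbf z)$ with*
$$A(\mathbf u)\le A(\mathbf v)+A(\mathbf w),\quad S_V(\mathbf u)\ge S_V(\mathbf v)+S_V(\mathbf w),\quad u_i(\mathfrak a)\ge v_i(\mathfrak a)+w_i(\mathfrak a).$$
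*In particular, $\Lambda(\mathbf u)\le\Lambda(\mathbf v)+\Lambda(\mathbf w)$ for every functional formed from these series.*

*Proof.* In each $V$ choose a basis compatible with both $\mathbf v$ and $\mathbf w$. Apply Lemma 2.2 at each $z_i$ to these basis vectors and the given ideals. Every basis vector $s$ then satisfies $\mathbf u(s)\ge\min_i(v_i(s)+w_i(s))\ge\mathbf v(s)+\mathbf w(s)$. ∎

We next translate functionals into linear programs. Given finitely many series $V_k$, let $\mathrm{Fl}$ be the product of their complete flag varieties. For $F\in\mathrm{Fl}$, let $\mathfrak b_{kj}(F)$ be the base ideal of the $j$-dimensional member of the flag in $V_k$. These ideals form an algebraic family $\mathfrak b(F)$. For $a=(a_{kj})$, put $\ell_k(a)=\|V_k\|^{-1}\sum_ja_{kj}$. We have two facts.

**(I)** If $(t,a)\in\bigcap_iC_{z_i}(\mathfrak b(F))$, the witnessing valuations form a tuple $\mathbf v$ with $A(\mathbf v)\le t$ and $S_{V_k}(\mathbf v)\ge\ell_k(a)$. To see this, use bases compatible with $F$.

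**(II)** Every $\mathbf v\in\operatorname{Val}(\mathbf z)$ arises in this way, with equalities. To see this, take flags refining the filtrations defined by $\mathbf v$, and set $t=A(\mathbf v)$ and $a_{kj}=\min_iv_i(\mathfrak b_{kj}(F))$.

**Lemma 3.2.** *Let $\Lambda$ be a functional that is nonnegative on $\operatorname{Val}(\mathbf x)$, and $V$ a series with $\dim V>r$. There is $b\in\mathbb Q_{\ge0}$ such that $\Lambda-bS_V$ is nonnegative on $\operatorname{Val}(\mathbf x)$ and vanishes at some $\mathbf w\in\operatorname{Val}(\mathbf x)$ with $S_V(\mathbf w)>0$.*

*Proof.* Include $V$ among the series, and call its linear form $\ell_V$. Minimize $t-\sum c_k\ell_k(a)$, subject to $\ell_V(a)=1$, over the cones $\bigcap_iC_{x_i}(\mathfrak b(F))$. By Lemma 2.3 these are finitely many rational linear programs.

Some nonzero section in $V$ vanishes at all $x_i$. So $S_V$ takes a positive value, and by (II) some program is feasible. The objective is nonnegative by (I). Thus the minimum $b\geq 0$ is attained at a rational point.

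By (II) and homogeneity, $\Lambda\ge bS_V$. By (I), some $\mathbf w$ has $\Lambda(\mathbf w)\le b$ and $S_V(\mathbf w)\ge1$. Equality follows at $\mathbf w$. ∎

For $h\in\mathcal O(U)$, define the family of *test ideals*
$$\mathfrak q_z=(h-h(z))+\mathfrak m_z^{\,r}\qquad(z\in U).$$
For a functional $\Lambda$ and $b\in\mathbb R$, let $T(\Lambda,b)$ be the set of $\mathbf z\in U^r$ for which some $\mathbf w\in\operatorname{Val}(\mathbf z)$ satisfies
$$\Lambda(\mathbf w)\le b,\qquad w_i(\mathfrak q_{z_i})\ge r\ \text{ for all }i.$$

**Lemma 3.3.** *The set $T(\Lambda,b)$ is closed in $U^r$.*

*Proof.* By (I) and (II), $\mathbf z$ belongs to this set exactly when there are $F$ and $(t,a)$ with $t-\sum c_k\ell_k(a)\le b$ and
$$(t,a,r)\in C_{z_i}(\mathfrak b(F),\mathfrak q_{z_i})\ \text{ for all }i.$$
Only finitely many $r$-tuples of cones occur. Hence finitely many vectors $(t,a)$ suffice as witnesses for all $\mathbf z$. For each of them, the displayed condition is closed in $U^r\times\mathrm{Fl}$ by Lemma 2.3. Its projection to $U^r$ is closed because $\mathrm{Fl}$ is proper. ∎

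## 4. Cutting down the centres

### 4.1. Choosing the series

Fix $0<\eta<1$ and a section $g\in H^0(X,m_0L)$, with $m_0>0$, that vanishes at none of the $x_i$. For a series $V$, put
$$\tau(V)=1-\frac{m_0}{\|V\|}\sum_{e\ge1}\dim\{s\in V:g^e\text{ divides }s\}.$$
This is the average degree, divided by $m$, that remains when all factors of $g$ are removed from a basis compatible with divisibility by $g$.

Let $\lambda_d(p)$ be the colength of $((y_1)+\mathfrak m^r)^p$ in $\mathbb C[[y_1,\dots,y_d]]$. It counts the exponents with $r\alpha_1+\alpha_2+\dots+\alpha_d<rp$, so
$$r\lambda_d(p)=(rp)^d/d!+O(p^{d-1}).$$
Put
$$\theta_d(V)=\frac r{\|V\|}\sum_{p\ge1}\max\{\dim V-r\lambda_d(p),\,0\}.$$

**Lemma 4.1.** *Let $Z$ be a subvariety of dimension $d>0$ containing some $x_i$. Let $Z'$ be a closed subset not containing $Z$. There is a series $V$ with $\dim V>r$ such that:*

- *every section in $V$ vanishes on $Z'$;*
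- *no nonzero section in $V$ vanishes identically on $Z$;*
- $\theta_d(V)\ge(1-\eta)(L^d\cdot Z)^{1/d}\,\tau(V)$.

*Proof.* Put $\sigma=(L^d\cdot Z)^{1/d}$. For $m$ divisible by $m_0$, let $R_m=H^0(X,I_{Z'}\otimes\mathcal O(mL))$. Let $\rho(m)$ be the dimension of its image on $Z$. The sheaf $I_{Z'}\mathcal O_Z$ has rank one, so Serre vanishing gives
$$\rho(m)=(\sigma m)^d/d!+O(m^{d-1}).$$

The image of $g^eR_{m-em_0}$ on $Z$ has dimension $\rho(m-em_0)$, since $g|_Z\ne0$. Choose a basis of the image of $R_m$ compatible with these subspaces. Lift each vector to $g^eR_{m-em_0}$ with $e$ maximal, and let $V$ be the span of the lifts.

Then $V$ has the first two properties and $\dim V=\rho(m)$. As $m\to\infty$,
$$\tau(V)\le1-\frac{m_0}m\sum_{e=1}^{m/m_0}\frac{\rho(m-em_0)}{\rho(m)}\ \longrightarrow\ 1-\int_0^1(1-u)^d\,du=\frac d{d+1},$$
$$\theta_d(V)\ \longrightarrow\ \int_0^\sigma\big(1-(u/\sigma)^d\big)\,du=\frac{\sigma d}{d+1}.$$
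Take $m$ large. ∎

### 4.2. The construction

We construct functionals $\Lambda_k$ and tuples $\mathbf v^k\in\operatorname{Val}(\mathbf x)$ such that
$$\Lambda_k\ge0\text{ on }\operatorname{Val}(\mathbf x),\qquad\Lambda_k(\mathbf v^k)=0.\tag{2}$$
Let $Z^k_i\ni x_i$ denote the centre of $v_i^k$. Start with $\Lambda_0=A$ and $\mathbf v^0$ trivial, so that all $Z_i^0=X$.

Suppose that $d_k=\max_i\dim Z_i^k$ is positive. Choose one centre $Z^k$ of dimension $d_k$. Let $Z'$ be the union of the centres $Z_i^k$ different from $Z^k$; it does not contain $Z^k$. Lemma 4.1 gives a series $V_k$. Lemma 3.2 then gives $c_k\geq0$ and $\mathbf w$ with
$$\Lambda_{k+1}:=\Lambda_k-c_kS_{V_k}\ge0\ \text{ on }\operatorname{Val}(\mathbf x),\qquad\Lambda_{k+1}(\mathbf w)=0,\qquad S_{V_k}(\mathbf w)>0.$$
No nonzero section in $V_k$ vanishes on $Z^k$. Hence $S_{V_k}(\mathbf v^k)=0$, and so $\Lambda_{k+1}(\mathbf v^k)=0$.

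Apply Lemma 3.1 to $\mathbf v^k$ and $\mathbf w$, with the series $V_0,\dots,V_k$ and the ideals of those $Z_i^k$ that are proper subvarieties. Call the result $\mathbf v^{k+1}$. It satisfies (2), and $Z_i^{k+1}\subset Z_i^k$ for all $i$.

Moreover $S_{V_k}(\mathbf v^{k+1})>0$, so some nonzero section in $V_k$ vanishes on all the new centres. Thus no new centre equals $Z^k$, and $\sum_i\dim Z_i^k$ strictly decreases. The construction ends at some $K\geq1$ with $Z_i^K=\{x_i\}$ for all $i$. Note that $d_0=n$ and $d_1\le n-1$.

### 4.3. The main inequality

Write $\theta_k=\theta_{d_k}(V_k)$.

**Proposition 4.2.** *For $0\le j<K$ we have $\sum_{k=j}^{K-1}c_k\theta_k\le d_j+r-1$.*

*Proof.* The construction did not involve $h$. We now choose $h\in\mathcal O(U)$ nonconstant on every positive-dimensional $Z_i^k\cap U$.

Put $\Pi_k=\prod_i(Z_i^k\cap U)$. These irreducible varieties decrease with $k$ and contain $\mathbf x$. Call $\mathbf z\in\Pi_k$ *general* if, whenever $\dim Z_i^k>0$, the variety $Z_i^k$ is smooth at $z_i$ and $d(h|_{Z_i^k})\ne0$ there. General tuples are dense in $\Pi_k$.

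For $\mathbf z\in\Pi_k$ we have $\mathbf v^k\in\operatorname{Val}(\mathbf z)$ and $\Lambda_k(\mathbf v^k)=0$. Lemma 3.1, applied with a large multiple of $\mathbf v^k$, therefore gives the following.

> $(*)$ Any $\mathbf w\in\operatorname{Val}(\mathbf z)$ can be replaced by $\mathbf u\in\operatorname{Val}(\mathbf z)$ such that $\Lambda_k(\mathbf u)\le\Lambda_k(\mathbf w)$, the values on a prescribed finite list of ideals do not decrease, and all $u_i(I_{Z_i^k})$ exceed a prescribed bound.

For $k=0$ the ideals $I_{Z_i^k}$ are zero, with value $+\infty$, and we take $\mathbf u=\mathbf w$.

*Step 1: $\Pi_j\subset T(\Lambda_j,d_j+r-1)$.*

By Lemma 3.3, it suffices to treat a general $\mathbf z\in\Pi_j$. Suppose $e=\dim Z_i^j>0$. Choose $y_1=h-h(z_i),y_2,\dots,y_e\in\mathcal O(U)$ restricting to regular parameters of $Z_i^j$ at $z_i$. Let $E_l\subset X$ be a prime divisor through $z_i$ on which $y_l$ vanishes. Since $\Delta\ge0$, we have $A(\operatorname{ord}_{E_l})\le1$.

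Adding $r\operatorname{ord}_{E_1},\operatorname{ord}_{E_2},\dots,\operatorname{ord}_{E_e}$ by Lemma 2.2 gives $w_i\in\operatorname{Val}(z_i)$ with
$$A(w_i)\le e+r-1,\qquad w_i(y_1)\ge r,\qquad w_i(y_l)\ge1\ \text{ for all } l.$$
If $e=0$, take $w_i$ trivial. Then $\Lambda_j(\mathbf w)\le A(\mathbf w)\le d_j+r-1$.

Use $(*)$ to arrange in addition that $u_i(I_{Z_i^j})\ge r$. At $z_i$ the maximal ideal is $(y_1,\dots,y_e)+I_{Z_i^j}$. Hence $u_i(\mathfrak q_{z_i})\ge r$, as required.

*Step 2: if $k<K$ and $\Pi_k\subset T(\Lambda_k,b)$, then $\Pi_k\subset T(\Lambda_{k+1},b-c_k\theta_k)$.*

Again it suffices to treat a general $\mathbf z\in\Pi_k$. Write $Z=Z^k$. Filter $V_k$ by
$$G^p=\{s\in V_k:\ s|_Z\in\mathfrak q_{z_i}^{\,p}\mathcal O_{Z,z_i}\text{ for all }i\text{ with }Z_i^k=Z\}.$$
Since $\mathbf z$ is general, $G^p$ has codimension at most $r\lambda_{d_k}(p)$. Since restriction to $Z$ is injective on $V_k$, there is $p_0$ with $G^{p_0}=0$.

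By hypothesis and $(*)$, there is $\mathbf u\in\operatorname{Val}(\mathbf z)$ with
$$\Lambda_k(\mathbf u)\le b,\qquad u_i(\mathfrak q_{z_i})\ge r,\qquad u_i(I_{Z_i^k})\ge rp_0.$$
Let $0\ne s\in G^p$, so that $p<p_0$. If $Z_i^k=Z$, then $s\in\mathfrak q_{z_i}^p+I_Z$ at $z_i$. Otherwise $s\in I_{Z_i^k}$, by the choice of $V_k$. In both cases $u_i(s)\ge rp$.

A basis compatible with $G^\bullet$ now gives
$$S_{V_k}(\mathbf u)\ge\frac r{\|V_k\|}\sum_{p\ge1}\dim G^p\ge\theta_k.$$
Thus $\Lambda_{k+1}(\mathbf u)\le b-c_k\theta_k$, which proves Step 2.

Since $\Pi_{k+1}\subset\Pi_k$, the two steps give
$$\mathbf x\in T\Big(\Lambda_K,\ d_j+r-1-\sum_{k=j}^{K-1}c_k\theta_k\Big).$$
The proposition follows because $\Lambda_K\ge0$ on $\operatorname{Val}(\mathbf x)$. ∎

## 5. Proof of Theorem B

### The degree

Put $b_k=c_k\tau(V_k)$ and $\sigma=(L^n)^{1/n}\ge1$. Lemma 4.1 and Proposition 4.2, with $j=0$ and $j=1$, give
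$$\sigma b_0+\sum_{k\ge1}b_k\le\frac{n+r-1}{1-\eta},\qquad\sum_{k\ge1}b_k\le\frac{n+r-2}{1-\eta}.$$
The second inequality is trivial if $K=1$. Add the two inequalities with weights $1/\sigma$ and $1-1/\sigma$. If $\eta$ was chosen small enough, we obtain
$$\sum_kb_k\le\frac{n+r-2+1/\sigma}{1-\eta}<c.\tag{3}$$

### Proof of (a)

Rescale $\mathbf v=\mathbf v^K$ so that $A(\mathbf v)=1$. In each $V_k$, choose a basis compatible both with $\mathbf v$ and with divisibility by $g$. List all the basis vectors as $(s_\alpha)$. Give those from $V_k$ the weight $\pi_\alpha=c_k/\|V_k\|$.

Write $s_\alpha=g^{e_\alpha}s'_\alpha$ with $e_\alpha$ maximal, where $s'_\alpha\in H^0(X,m'_\alpha L)$ and $m'_\alpha\ge0$. Since $g(x_i)\neq0$, each valuation in $\operatorname{Val}(x_i)$ takes the same value on $s_\alpha$ and $s'_\alpha$. By the definition of $\tau$ and by (3),
$$\langle\pi,m'\rangle=\sum_kb_k<c.$$

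Let $P_i=\{a:(1,a)\in C_{x_i}((s_\alpha))\}$. This is a rational polytope; it is bounded because $(X,\Delta)$ is klt at $x_i$. By (2), $\langle\pi,a\rangle\le1$ on $\bigcap_iP_i$. Equality holds at the point $a^*=(\mathbf v(s_\alpha))_\alpha$ of this intersection.

Linear programming duality gives rational vectors $\pi^i$ with
$$\pi=\sum_i\pi^i,\qquad\sum_it_i\le1,\quad\text{where }t_i=\max_{a\in P_i}\langle\pi^i,a\rangle\geq 0.$$
We may assume $\pi^i\ge0$. Indeed, $P_i$ lies in the nonnegative orthant and is stable under decreasing coordinates within it. So replacing $\pi^i$ by its positive part does not change $t_i$. We can then decrease the entries until their sum is $\pi$ again, and this does not increase any $t_i$.

Now $1=\sum_i\langle\pi^i,a^*\rangle\le\sum_it_i\le1$. Hence $\sum t_i=1$ and $\langle\pi^i,a^*\rangle=t_i$ for all $i$. By averaging, some $i$ has $t_i>0$ and $\langle\pi^i,m'\rangle\le t_i\langle\pi,m'\rangle$. For this $i$, set
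$$D=\frac1{t_i}\sum_\alpha\pi^i_\alpha\operatorname{div}(s'_\alpha).$$
Then $D\sim_{\mathbb Q}c'L$ with $c'<c$.

If $w\in\operatorname{Val}(x_i)$ and $A(w)=1$, then $(w(s_\alpha))\in P_i$, so $w(D)\le1$. Thus $(X,\Delta+D)$ is lc at $x_i$. For every $j$, the valuation $v_j$ has centre $\{x_j\}$ and
$$v_j(D)\ge\langle\pi^i,a^*\rangle/t_i=1\ge A(v_j).$$
This proves (a).

### Proof of (b)

Choose $l$ such that $lL$ is Cartier and $\mathcal O(lL)\otimes\prod_j\mathfrak m_{x_j}$ is globally generated. Let $G$ be the divisor of a general section of this sheaf. Choose rational numbers $0<\varepsilon\ll\delta\ll1$ with $c'+l\delta<c$ and $\varepsilon v_j(D)\le\delta v_j(G)$ for all $j$. Put
$$D'=(1-\varepsilon)D+\delta G,\qquad J=\mathcal J(X,\Delta+D').$$

The zero set of $J$ contains all $x_j$ and the non-klt locus of $(X,\Delta)$. The pair $(X,\Delta+(1-\varepsilon)D)$ is klt near $x_i$. By Bertini's theorem, $x_i$ is therefore isolated in that zero set.

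The divisor $M-(K_X+\Delta+D')$ is ample, so Nadel vanishing gives $H^1(X,J\otimes\mathcal O(M))=0$. Hence some section of $M$ is nonzero at $x_i$ and vanishes on the rest of the zero set of $J$. Induction on $r$, applied to the remaining points, proves (b). ∎

## 6. Proofs of Theorem A and the corollaries

A projective qlc pair $[X,\omega]$ is a reduced projective scheme with an $\mathbb R$-Cartier class $\omega$ and a quasi-log structure in the sense of [Am] and [F3, Chapter 6], with empty non-qlc locus. It has finitely many *strata*, which include its irreducible components. Projective slc pairs are qlc [F2].

For a stratum $W$, let $W_-$ be the union of the strata properly contained in $W$. We use three known results.

**(Q1)** The intersection of two strata is a union of strata, and $W\setminus W_-$ is normal [F3, §6.3].

**(Q2)** A reduced union $X'$ of strata is seminormal. If $M$ is Cartier and $M-\omega$ is ample, then $H^0(X,M)\to H^0(X',M)$ is surjective [F3, §§6.2–6.3]. This is where the injectivity theorem of [F1] enters.

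**(Q3)** Let $\nu:W^\nu\to W$ be the normalization of a stratum, and $H$ an ample $\mathbb R$-divisor on $W^\nu$. There is an effective $\mathbb R$-divisor $\Delta$ with $K_{W^\nu}+\Delta\sim_{\mathbb R}\nu^*\omega+H$ whose non-klt locus is $\nu^{-1}(W_-)$ [F5, Theorem 1.1].

*Proof of Theorem A.* By (Q1), each $x_j$ lies in a smallest stratum $W_j$. Choose $W$ maximal among the $W_j$, and put
$$I=\{j:W_j=W\},\qquad Y=\bigcup_{j\notin I}W_j.$$
Then $W\cap Y\subset W_-$, and $x_j\in W\setminus W_-$ for $j\in I$.

By (Q2) and induction on $r$, it suffices to find sections of $M$ on $W\cup Y$ that vanish on $Y$ and take arbitrary values at the $x_j$ with $j\in I$. This is clear if $W$ is a point.

Let $d=\dim W>0$ and $\kappa=d+r-1$. Every component of $X$ through a point $x_j$ with $j\in I$ contains $W$. The hypothesis therefore gives $N^{\dim Z}\cdot Z\ge\kappa^{\dim Z}$ for every positive-dimensional $Z\subset W$ through such a point. It also gives $N^d\cdot W>\kappa^d$, because either $W$ is a component or $n_W>d$.

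Choose $c$ with
$$\kappa-1+\kappa\,(N^d\cdot W)^{-1/d}<c<\kappa.$$
Choose a $\mathbb Q$-Cartier $\mathbb Q$-divisor $L$ on $W^\nu$ such that both $L-\nu^*N/\kappa$ and $\nu^*N-cL$ are ample. The map $\nu$ is an isomorphism near the $x_j$ with $j\in I$. So $L$ and $c$ satisfy the numerical hypotheses of Theorem B at these points.

Apply (Q3) with $H$ small enough that $\nu^*M-(K_{W^\nu}+\Delta)-cL$ is ample. We may perturb $\Delta$ to a $\mathbb Q$-divisor while keeping this ampleness and the non-klt locus. Indeed, consider the divisors $\Delta'$ supported on $\operatorname{Supp}\Delta$ with $K_{W^\nu}+\Delta'$ $\mathbb R$-Cartier. Requiring the zero log discrepancies on a fixed log resolution to remain zero defines a rational affine subspace. Take a rational point of it near $\Delta$.

Theorem B(b) now gives sections of $\nu^*M$ with the prescribed values that vanish on $\nu^{-1}(W_-)$. Extend them by zero on the other components of the normalization of $W\cup Y$. They are constant on the fibres of that normalization, so they descend to $W\cup Y$ by seminormality. ∎

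*Proof of Corollary 1.* Apply Theorem A with $N=mL$, using that each $L^d\cdot Z$ is a positive integer. ∎

*Proof of Corollary 2.* (1) Apply Theorem A with $N=(n+r)K_X$ for $r=1,2$. For the last assertion, pass to the canonical model. Its canonical divisor is ample and Cartier by the base point free theorem.

(2) The base point free theorem for slc pairs [F2] gives $f:X\to X_0$ with $f_*\mathcal O_X=\mathcal O_{X_0}$ and $P\sim f^*L$, where $L$ is ample and Cartier. For small $\varepsilon>0$, choose a general effective $\Delta'\sim_{\mathbb R}(a-\varepsilon)P-(K_X+\Delta)$ with $(X,\Delta+\Delta')$ slc. Composing a quasi-log resolution of this pair with $f$ makes $[X_0,(a-\varepsilon)L]$ a qlc pair. Apply Theorem A with $r=1$ and $N=(m-a+\varepsilon)L$.

(3) Kawamata [Ka2, Theorem 1.7] proved that $R^qf_*\omega_Y\otimes L^m$ is generated at $x$ under the following condition: for every klt pair $(X,\Delta)$ with $\Delta$ an effective $\mathbb Q$-divisor, there is an effective $\mathbb Q$-divisor $D\equiv c'L$ with $c'<m$ such that $(X,\Delta+D)$ is lc at $x$ and has $\{x\}$ as an lc centre. Theorem B(a) with $r=1$ supplies $D$. ∎

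## 7. The normal crossing hypothesis is necessary

Popa–Schnell [PS, Conjecture 1.3] conjectured that $f_*\omega_Y^{\otimes k}\otimes L^l$ is globally generated for $l\ge k(\dim X+1)$, for every morphism $f:Y\to X$ of smooth projective varieties and every ample $L$. A variant of Miranda's example [La, Example 5.2.1] shows that this fails already for $k=1$.

**Proposition 7.1.** *For every $l\ge1$ there are a generically finite surjection $f:Y\to X$ of smooth projective surfaces and an ample line bundle $L$ such that $f_*\omega_Y\otimes L^l$ is not globally generated.*

*Proof.* Take $d>\max(l,2)$. Let $Z$ be the rational plane curve $y^{d-1}z=x^d$, with cusp $p$. Reducible and nonreduced curves have codimension at least two in $|\mathcal O(d)|$. So all members of a general pencil through $Z$ are integral.

Blow up the $d^2$ base points to obtain $X\to\mathbb P^1$, with fibre class $F$ and an exceptional section $E$. The divisor $L=2F+E$ is ample by Nakai's criterion. We have $L\cdot Z=1$ and $K_X\cdot Z=d(d-3)$.

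Take $e>d(d-1)$. Let $Y$ resolve the $e$-fold cyclic cover of $X$ branched along $Z$ and $e-1$ general fibres. By the cyclic cover formula [EV, §3], $f_*\omega_Y\otimes L^l$ has the direct summand
$$\mathcal F=\mathcal O_X\big(K_X+(e-1)F+lL\big)\otimes\mathcal J\big((1-1/e)Z\big).$$
By Howald's formula [La, §9.3.C], the multiplier ideal is generated at $p$ by the monomials $x^ay^b$ with $\frac{a+1}d+\frac{b+1}{d-1}>1-\frac1e$. It therefore equals $\mathfrak m_p^{d-2}$, and $\dim\mathcal F/\mathfrak m_p\mathcal F=d-1$.

The equation of $Z$ lies in $\mathfrak m_p^{d-1}$. So the class of a section in $\mathcal F/\mathfrak m_p\mathcal F$ depends only on its restriction to $Z$. On the normalization $\mathbb P^1$ of $Z$, these restrictions have degree $d(d-3)+l$ and vanish to order at least $(d-1)(d-2)$ over $p$. They span a space of dimension at most $l-1<d-1$. Hence $\mathcal F$ is not generated at $p$. ∎
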